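\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem*{remark*}{Remark}
\newtheorem*{notations}{Notations}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\dC}{d_{\cC}}
\newcommand{\FC}{F_{\cC}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\step}[1]{\medskip\noindent$\bullet$ \textsf{#1}}
\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\dimN}{dim_N}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cd}{cd}

\begin{document}

\title[Asymptotic dimension of Hilbert geometries]
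{Asymptotic dimension of Hilbert geometries and aspherical manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every $n$-dimensional Hilbert geometry is shown to have asymptotic dimension and
Assouad--Nagata dimension equal to $n$. The same argument shows that the asymptotic
dimension of the fundamental group of a closed aspherical smooth $n$-manifold is either
$n$ or infinite.
\end{abstract}

\maketitle

\section{Introduction}

Let $\cC$ be a non-empty bounded open convex subset of $\RR^n$, with $n\geq1$. If
$x\neq y$ are in $\cC$, the line through them meets $\partial\cC$ at two points $a$ and
$b$, which we name so that $a,x,y,b$ come in this order. The formula
$$
\dC(x,y):=\frac12\ln\frac{|y-a|\,|x-b|}{|x-a|\,|y-b|}
$$
defines the \emph{Hilbert metric}, and $(\cC,\dC)$ is called a \emph{Hilbert domain}. It
is a proper metric space in which segments are geodesics and balls are convex. We refer
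to \cite{Bus55,LN12} for these facts.

\medskip

An \emph{$(r,D,m)$-cover} of a metric space $X$ is a cover by sets of diameter at most
$D$ such that no set of diameter at most $r$ meets more than $m+1$ of them. Gromov's
\emph{asymptotic dimension} $\asdim X$ is the least $m$ such that for each $r>0$ there
is an $(r,D,m)$-cover for some finite $D$. The \emph{Assouad--Nagata dimension}
$\dimN X$ is defined in the same way, except that $D$ must be at most a fixed multiple
of $r$. Thus $\asdim X\leq\dimN X$. See \cite{BD08,Gro93,LS05} for background.

\medskip

Both invariants equal $n$ for ellipsoids and for simplices, whose Hilbert geometries are
hyperbolic space and a normed space. Colbois, Vernicos and Verovic \cite{CVV11} proved
that a polygon is bi-Lipschitz equivalent to the Euclidean plane. Bernig \cite{Ber09}
and Vernicos \cite{Ver15} extended this to polytopes, which therefore have dimension $n$
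too. No other Hilbert domain embeds quasi-isometrically into a Euclidean space
\cite{CV11}.

For a general domain, Mineyama and Oguni \cite{MO14} proved that $\asdim\cC\geq n$, with
equality when $n=2$, and left the higher dimensions open. Their planar result is now a
case of theorems on geodesic planes due to Fujiwara and Papasoglu \cite{FP21} and to
J{\o}rgensen and Lang \cite{JL22}.

\medskip

There is a parallel question for a closed aspherical $n$-manifold $M$. One always has
$\asdim\pi_1(M)\geq n$. Equality holds in the word hyperbolic case \cite{BL08} and in
the locally symmetric case (see \cite{HP13}), whereas Sapir \cite{Sap14} gave examples
where the value is infinite. To our knowledge, it has remained open whether a finite
value larger than $n$ can occur. The closest work is that of Dranishnikov \cite{Dra09},
who characterized finite asymptotic dimension by means of bounded integral cochains.

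\medskip

We answer both questions. Every Hilbert domain in $\RR^n$ satisfies
$\asdim\cC=\dimN\cC=n$, with constants that depend only on $n$
(Theorem~\ref{thm:hilbert}). If $M$ is smooth, then $\asdim\pi_1(M)$ is $n$ or $\infty$,
and the same alternative holds for Hadamard manifolds (Theorem~\ref{thm:aspherical}).

\medskip

One step of our proof resembles the method of \cite{CVV11}: cut the domain into triangles,
straighten each one with logarithmic coordinates, estimate the metric by comparing
nested convex sets, and paste the pieces. For a general domain such a map cannot be
bi-Lipschitz, but we need only a Lipschitz bound. We inscribe in $\cC$ the
simplices of the nerve of a cover and parametrize them by exponential coordinates. This
gives a map from the nerve to $\cC$ with the right Lipschitz constant
(Proposition~\ref{prop:hilbert}).

It follows that a fine nerve maps to a coarse one through an $n$-dimensional space. The
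obstruction to avoiding the top simplices of the coarse nerve then has a \emph{real}
primitive which is bounded independently of the scale. We round this primitive to an
integral one and paste again, this time from finitely many model maps. The dimension of
the cover drops by one (Proposition~\ref{prop:reduction}).

\begin{remark*}
For complexes that are not manifolds, our argument stops one step short. If a group has
a finite classifying space of dimension $n$ and finite asymptotic dimension, we obtain
the upper bound $n+1$, and we do not know whether $n$ holds. For the mapping class group
in genus $g\geq2$ this leaves the two values $4g-5$ and $4g-4$
(Corollary~\ref{cor:mcg}). The best earlier upper bound known to us is quadratic in $g$
\cite{BHS17}.
\end{remark*}

\section{Preliminaries}\label{sec:prelim}

The two results that Section~\ref{sec:dimension} relies on are
Proposition~\ref{prop:hilbert}, which concerns Hilbert domains, and
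Proposition~\ref{prop:reduction}, which concerns general metric spaces.

\begin{notations}
A point $y$ of a simplicial complex is identified with its vector $(y_v)$ of barycentric
coordinates. Complexes used as nerves carry the $\ell^1$-distance $\norm{y-y'}$, so
their simplices have diameter at most $2$. We write $\cH^j$ for the $j$-dimensional
Hausdorff measure.

The metric $\dC$ is the length metric of the continuous Finsler norm
$$
\FC(x,v):=\frac12\Big(\frac1{t^-}+\frac1{t^+}\Big),
\qquad\text{where } t^\pm>0 \text{ and } x\pm t^\pm v\in\partial\cC .
$$
This norm decreases when the domain is enlarged. By John's theorem and a partition of
unity, $\cC$ carries a smooth Riemannian metric whose norm is comparable to $\FC$, with
constants that depend only on $n$. We fix one and denote its volume by $\vol$.

We also identify $\cC$ with $\cC\times\{1\}\subset\RR^{n+1}$, and we order $\RR^{n+1}$
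by the closed cone over it. For $x,y$ in the interior of this cone, put
$M(x/y):=\inf\{t>0\mid x\leq ty\}$. The Hilbert distance between the points of $\cC$ on
the rays through $x$ and $y$ is $\frac12\ln\big(M(x/y)M(y/x)\big)$
\cite[Chapter~2]{LN12}. When $x,y\in\cC$, both factors are at least $1$, and hence
\begin{equation}\label{eq:order}
x\leq e^{2\dC(x,y)}\,y .
\end{equation}
\end{notations}

\begin{definition}
A metric space $X$ has \emph{$m$-fillings with gauge} $\Lambda:(0,\infty)\to(0,\infty)$
if the following holds for all $s>0$. Let $N$ be a locally finite simplicial complex of
dimension at most $m$. Let points $x_v\in X$ be given for its vertices, with
$d(x_u,x_v)\leq s$ whenever $u$ and $v$ are adjacent. Then there is a map $q:N\to X$
that is $\Lambda(s)$-Lipschitz on each simplex and satisfies
$d(q(v),x_v)\leq\Lambda(s)$ for all $v$.

We say that $X$ has \emph{fillings} if it has $m$-fillings for every $m$. It has
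\emph{linear fillings} if each gauge can be taken to be linear.
\end{definition}

\begin{proposition}\label{prop:hilbert}
There are positive constants $m_n$, $C_n$ and $c_n$ such that every Hilbert domain
$\cC\subset\RR^n$ has the following properties.
\begin{enumerate}
\item For each $m$, it has $m$-fillings with gauge $\Lambda(s)=48(m+1)s$.
\item For each $r>0$, it has an $(r,C_nr,m_n)$-cover.
\item Each ball of radius $\rho>0$ has volume at least $c_n\rho^n$.
\end{enumerate}
\end{proposition}

Point~(3) is essentially due to Vernicos \cite{Ver13}. The comparison with a symmetric
space in Point~(2) is also a known device (compare \cite{DGK24}). We give proofs because
we need uniform constants. They use the following form of the local boundedness proved
in \cite{CV07}.

\begin{lemma}\label{lem:local}
If $\dC(x,y)\leq s$, then $e^{-2s}\FC(x,\cdot)\leq\FC(y,\cdot)\leq e^{2s}\FC(x,\cdot)$.
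Consequently, on the ball $B(x,s)$, the metric $\dC$ is $e^{2s}$-bi-Lipschitz equivalent
to the metric of the norm $\FC(x,\cdot)$.
\end{lemma}

\begin{proof}
Put $t:=e^{-2s}$. By \eqref{eq:order} we have $y=tx+(1-t)z$ for some
$z\in\overline{\cC}$. The homothetic copy $t\cC+(1-t)z$ is contained in $\cC$, and its
Finsler norm at $y$ is $t^{-1}\FC(x,\cdot)$. This gives the upper bound, and the lower
bound follows by exchanging $x$ and $y$. For the last assertion, integrate along
segments, which stay in the ball.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hilbert}]~

\step{Point~(1):}
By \eqref{eq:order}, $x_u\leq e^{2s}x_v$ whenever $u$ and $v$ belong to a common
simplex.

Suppose first that $s\geq1$. Put $A:=3(m+1)s$ and
$$
Q(y):=\sum_v\big(e^{Ay_v}-1\big)\,x_v\qquad(y\in N),
$$
and let $q(y)$ be the point of $\cC$ on the ray through $Q(y)$. Then $q(v)=x_v$. Fix a
simplex $\sigma$ and a point $y\in\sigma$. Some coordinate $y_u$ is at least $1/(m+1)$,
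and the corresponding coefficient is at least $e^{3s}-1\geq e^{2s}$. Hence
$x_v\leq Q(y)$ for every vertex $v$ of $\sigma$, and
$$
0\leq\frac{\partial Q}{\partial y_v}=A\big(e^{Ay_v}-1\big)x_v+Ax_v\leq 2A\,Q(y).
$$
So $\ln(\ell\circ Q)$ is $2A$-Lipschitz on $\sigma$ for every non-zero linear form
$\ell$ that is non-negative on the cone. For $y,y'\in\sigma$ this gives
$M(Q(y)/Q(y'))\leq e^{2A\norm{y-y'}}$. Thus $q$ is $2A$-Lipschitz on $\sigma$.

If $s<1$, put $q(y):=\sum_vy_vx_v$. For vertices $u,v$ of $\sigma$, we have
$\pm(x_v-x_u)\leq(e^{2s}-1)x_u$, and $x_u\leq e^{2s}q(y')$ for $y'\in\sigma$. Since
$q(y)-q(y')=\sum_v(y_v-y'_v)(x_v-x_u)$, we obtain
$$
q(y)\leq\big(1+e^{2s}(e^{2s}-1)\norm{y-y'}\big)\,q(y').
$$
Hence $q$ is Lipschitz on $\sigma$ with constant $e^{2s}(e^{2s}-1)\leq48s$.

\step{Point~(2):}
If $r\leq1$, take the closed balls of radius $r$ centred at the points of a maximal
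$r$-separated set. If a set of diameter at most $r$ contains $x$, the balls that it
meets have their centres in the closed ball $B(x,2r)$. By Lemma~\ref{lem:local} and a
volume count in the normed space, their number is bounded in terms of $n$.

Now let $r>1$. For $x\in\cC$, consider the symmetric convex body
$I_x:=\{v\in\RR^{n+1}\mid -x\leq v\leq x\}$ and its John ellipsoid $E_x$, so that
$E_x\subset I_x\subset\sqrt{n+1}\,E_x$. Note that $I_x\subset tI_y$ if and only if
$x\leq ty$.

Let $Y=\mathrm{SL}_{n+1}(\RR)/\mathrm{SO}(n+1)$ be the space of centred ellipsoids up to
homothety. Put $d_Y(E,E'):=\ln(tt')$, where $t$ and $t'$ are the least numbers with
$E\subset tE'$ and $E'\subset t'E$. This is the oscillation of the logarithms of the
semi-axes of $E$ relative to $E'$, so $d_Y$ is bi-Lipschitz equivalent to the symmetric
Riemannian metric. The inclusions above give
$$
|d_Y(E_x,E_y)-2\dC(x,y)|\leq\ln(n+1).
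$$
Homogeneous Hadamard manifolds have finite Assouad--Nagata dimension
\cite[Section~3]{LS05}. So $Y$ has $(t,Ct,m)$-covers for all $t>0$, where $C$ and $m$
depend only on $n$. Pull back such a cover by $x\mapsto E_x$, with $t=2r+\ln(n+1)$.

\step{Point~(3):}
Let $\rho\leq1$. By Lemma~\ref{lem:local}, the ball $B(x,\rho)$ contains all points
$x+v$ with $\FC(x,v)<e^{-2}\rho$, and on this set the Riemannian metric is uniformly
comparable to its value at $x$. This proves the estimate for $\rho\leq1$.

For larger radii, it is now enough to find in every closed ball $B(x,\rho)$ at least
$2^{-n(n+1)/2}\rho^n$ points at mutual distance at least $1/2$. We argue by induction on
$n$, starting from a single point in dimension $0$. Take a chord $[a,b]$ through $x$ with
$|x-a|\leq|x-b|$. Take an affine function $\ell$ that is positive on $\cC$ with
$\ell(a)=0$ and $\ell(x)=1$. For each integer $i\in[0,\rho/2]$, put
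$x_i:=a+e^{-i}(x-a)$. Then $\dC(x,x_i)\leq i$.

The slice $\cC\cap\{\ell=e^{-i}\}$ is an isometrically embedded Hilbert domain of
dimension $n-1$ that contains $x_i$. By \eqref{eq:order}, distinct slices are at
distance at least $1/2$. There are at least $\rho/2$ slices, and we apply the induction
hypothesis in each of them to the ball of centre $x_i$ and radius $\rho/2$.
\end{proof}

\bigskip

We turn to the main step.

\begin{proposition}\label{prop:reduction}
Let $k\geq n\geq1$, and let $X$ be a proper metric space with $\cH^{n+1}(X)=0$. Assume
that $X$ has an $(r,D,k+1)$-cover and $(k+1)$-fillings with gauge $\Lambda$, and put
$\lambda:=\Lambda(2D+2r)$. Let $\rho\geq\lambda$, and assume that one of the following
holds:
\begin{enumerate}
\item[(a)] $k>n$;
\item[(b)] $k=n$, and $X$ is an oriented Riemannian $n$-manifold without boundary in
which every open ball of radius $\rho$ has volume at least $\lambda^n$.
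\end{enumerate}
Put $R:=33(k+2)^2\rho$. If $X$ has an $(R,D',k+1)$-cover, then it has an
$$
(\kappa r,\;D'+R+2D+2r+6\lambda,\;k)\text{-cover},
$$
where $\kappa>0$ depends only on $k$.
\end{proposition}

\begin{remark*}
The use of an obstruction cochain to lower the dimension of a nerve goes back to
Alexandroff. Its version with bounded cochains is due to Dranishnikov \cite{Dra09}.
Rounding real cochains is familiar from bounded cohomology \cite{Ger92} and from
quantitative topology \cite{CDMW18}. Our contribution is the construction, in Steps~2
and~3 below, of a primitive that has integral periods and a bound independent of $r$.
\end{remark*}

The proof needs two lemmas. The first is the usual dictionary between covers and
nerves.

\begin{lemma}\label{lem:nerve}
Let $X$ be a proper metric space.
\begin{enumerate}
\item An $(r,D,m)$-cover yields a locally finite complex $N$ of dimension at most $m$
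and an $8(m+1)/r$-Lipschitz map $p:X\to N$. The sets $\{p_v>0\}$ are non-empty and have
diameter at most $D+r$, a bounded set meets finitely many of them, and $N$ is their
nerve.
\item Let $G$ be a $\mu$-Lipschitz map from $X$ to a complex of dimension at most $m$,
and suppose that each set $\{G_w>0\}$ has diameter at most $D$. Then $X$ has a
$\big(1/(2(m+1)\mu),D,m\big)$-cover.
\item If a map between complexes is $C$-Lipschitz on each simplex, with $C\geq1$, then
it is $2C$-Lipschitz.
\end{enumerate}
\end{lemma}

\begin{proof}~

\step{Point~(1):}
Let $B_v$ be the non-empty members of the cover. Put
$\psi_v(x):=\max\{0,r/2-d(x,B_v)\}$ and $p:=\psi/\norm{\psi}$. At each point, at most
$m+1$ of the $\psi_v$ are non-zero, and $\norm\psi\geq r/2$. Hence
$$
\norm{p(x)-p(x')}\leq\frac{2\norm{\psi(x)-\psi(x')}}{\norm{\psi(x)}}
\leq\frac{8(m+1)}r\,d(x,x').
$$
The finiteness statements hold because a bounded set is covered by finitely many sets of
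diameter at most $r$.

\step{Point~(2):}
The sets $\{G_w\geq1/(m+1)\}$ cover $X$. If a set of diameter at most $1/(2(m+1)\mu)$
meets the one indexed by $w$, then $G_w>0$ on the whole set. This happens for at most
$m+1$ vertices $w$.

\step{Point~(3):}
Given $y$ and $y'$, let $u$ be their coordinatewise minimum, so that
$\norm u=1-\norm{y-y'}/2$. If $u=0$, then $\norm{y-y'}=2$ and there is nothing to prove.
Otherwise $u/\norm u$ shares a simplex with $y$ and a simplex with $y'$, and it is
within $\norm{y-y'}$ of both points.
\end{proof}

\begin{lemma}\label{lem:rounding}
Let $(N,N_0)$ be a simplicial pair with finitely many simplices outside $N_0$, and let
$k\geq1$. Let $\beta$ be a real relative $k$-cochain that takes integer values on all
integral relative $k$-cycles. Then there is an integral relative $k$-cochain $b$ with
$\delta b=\delta\beta$ and $\max|b|\leq\max|\beta|+k+1$, the maxima being taken over
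simplices.
\end{lemma}

\begin{proof}
The group of relative cycles is a direct summand of the group of relative chains. So
some integral cochain $b_0$ agrees with $\beta$ on cycles. The difference $\beta-b_0$
factors through $\partial$. Since $\RR$ is divisible, $\beta-b_0=\delta\gamma$ for a
real relative $(k-1)$-cochain $\gamma$. Orient the simplices and write
$\gamma=\gamma_0+\gamma_1$, where $\gamma_0$ is integral and $|\gamma_1|<1$ on each
simplex. Then $b:=b_0+\delta\gamma_0=\beta-\delta\gamma_1$ has the required properties.
\end{proof}

We will integrate forms over Lipschitz chains, using the following standard facts
\cite[\S\S3.2 and~4.1]{Fed69}. Stokes' formula holds. A $j$-form has integral zero over
a $j$-chain whose image is $\cH^j$-null. An integral $j$-chain in an oriented
$j$-manifold acts on forms by integration against an integer-valued multiplicity
function. This function is almost everywhere constant on any connected open set that
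misses the boundary of the chain.

\begin{proof}[Proof of Proposition~\ref{prop:reduction}]
Throughout the proof, $C_1,C_2,\dots$ denote constants that depend only on $k$.

\step{Step~1: the two nerves.}
Apply Lemma~\ref{lem:nerve}(1) to the two covers. We obtain maps $p:X\to N$ and
$P:X\to L$, where $N$ and $L$ have dimension at most $k+1$. Fix total orders on their
vertices. These orient each simplex and identify it with a standard simplex.

Choose points $x_v\in\{p_v>0\}$. Adjacent vertices give points at distance at most
$2D+2r$. So there is a map $q:N\to X$, which is $\lambda$-Lipschitz on simplices, with
$d(q(v),x_v)\leq\lambda$. It satisfies
\begin{equation}\label{eq:close}
d(q(p(x)),x)\leq D+r+3\lambda\qquad\text{for all }x\in X.
\end{equation}

Put $f:=P\circ q$ and $a:=1/(2(k+2))$. The choice of $R$ gives
\begin{equation}\label{eq:slow}
\mathrm{Lip}(P)\cdot\rho<a/2 .
\end{equation}
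Since $\lambda\leq\rho$, the map $f$ is $1$-Lipschitz on each simplex of $N$, and the
image of each simplex has diameter less than $a$.

For each vertex $v$ of $N$, choose a vertex $\varphi(v)$ of $L$ at which $f(v)$ has
coordinate at least $2a$. Then
\begin{equation}\label{eq:weights}
f_{\varphi(v)}(y)\geq a\qquad\text{whenever $v$ and $y$ lie in a common simplex.}
\end{equation}
In particular, $\varphi$ extends to a simplicial map $N\to L$.

Let $\tau$ be a $(k+1)$-simplex of $L$. For $t>0$, let $\tau_t$ be the set of points of
$\tau$ whose $k+2$ coordinates are all at least $t$. It has non-empty interior when
$t<2a$. Let $\cS_\tau$ be the set of simplices $\sigma$ of $N$ for which $f(\sigma)$
meets $\tau_a$. We record three facts.
\begin{enumerate}
\item[(i)] The set $\cS_\tau$ is finite, because $P^{-1}(\tau_a)$ is bounded. A simplex
that contains a member of $\cS_\tau$ is itself a member. Hence the remaining simplices
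form a subcomplex $N_\tau$.
\item[(ii)] If $\sigma\in\cS_\tau$, then all the coordinates indexed by $\tau$ are
positive on $f(\sigma)$. As $\dim L\leq k+1$, this forces
$f(\sigma)\subset\operatorname{int}\tau$, and then $\varphi(\sigma)\subset\tau$ by
\eqref{eq:weights}. In particular, the sets $\cS_\tau$ are pairwise disjoint.
\item[(iii)] If $\varphi(\sigma)=\tau$, then $\sigma\in\cS_\tau$, by \eqref{eq:weights}.
\end{enumerate}

\step{Step~2: a bounded real primitive.}
Fix $\tau$. In this step and the next, cochains and cycles are those of the pair
$(N,N_\tau)$. For a $(k+1)$-simplex $\omega\in\cS_\tau$, let $o(\omega)\in\{0,\pm1\}$ be
the degree of $\varphi:\partial\omega\to\partial\tau$.

On the members of $\cS_\tau$ and their faces, consider the homotopy
$$
H(y,t):=(1-t)f(y)+t\varphi(y)\in\tau\qquad(0\leq t\leq1).
$$
Write $H\sigma$ for the prism chain over $\sigma$, oriented so that
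\begin{equation}\label{eq:prism}
\partial H\sigma+H\partial\sigma=\varphi\sigma-f\sigma .
\end{equation}

We claim that $H\sigma$ misses $\tau_a$ if $\sigma$ is a face that does not belong to
$\cS_\tau$. Indeed, suppose that $H(y,t)\in\tau_a$ with $y\in\sigma$, and let $w$ be a
vertex of $\tau$. If $w$ is a vertex of $\varphi(\sigma)$, then $f_w(y)\geq a$ by
\eqref{eq:weights}. If it is not, then $f_w(y)\geq(1-t)f_w(y)=H_w(y,t)\geq a$. Thus
$f(y)\in\tau_a$, and $\sigma\in\cS_\tau$.

Let $\eta$ be a smooth $(k+1)$-form of integral $1$ with compact support in the interior
of $\tau_{3a/2}$. We use the same form on the standard simplex for every $\tau$. For each
$k$-simplex $\sigma\in\cS_\tau$, put
$$
\beta_0(\sigma):=\int_{H\sigma}\eta .
$$
As $f$ and $\varphi$ are $1$-Lipschitz on $\sigma$, we have $|\beta_0|\leq C_1$. For a
$(k+1)$-simplex $\omega\in\cS_\tau$, the claim and \eqref{eq:prism} give
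$$
\delta\beta_0(\omega)=\int_{H\partial\omega}\eta
=\int_{\varphi\omega}\eta-\int_{f\omega}\eta-\int_{\partial H\omega}\eta .
$$
The first term on the right is $o(\omega)$. The second vanishes because
$f(\omega)\subset P(X)$, which is $\cH^{n+1}$-null and hence $\cH^{k+1}$-null. The third
vanishes because $d\eta=0$. Therefore $\delta\beta_0=o$.

\step{Step~3: integral periods.}
The set $P(X)\cap\tau_a$ is compact and $\cH^{k+1}$-null. So there is a small open ball
$B\subset\tau_{3a/2}$ that misses $P(X)$. Choose a smooth $(k+1)$-form $\eta'$ of
integral $1$ with compact support in $B$. Then $\eta-\eta'=d\theta$ for a smooth
$k$-form $\theta$ with compact support in the interior of $\tau_{3a/2}$. We have no
bound on $\theta$, and none will be needed.

Let $z$ be an integral relative $k$-cycle. We view it as a combination of members of
$\cS_\tau$ whose boundary lies in $N_\tau$. By \eqref{eq:prism},
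$$
\partial Hz=\varphi z-fz-H\partial z .
$$
Here $\varphi z$ lies in $\partial\tau$, the chain $H\partial z$ misses $\tau_a$, and
$fz$ misses $B$. So the multiplicity of $Hz$ is constant on $B$, and $\int_{Hz}\eta'$ is
an integer. Stokes' formula now gives
\begin{equation}\label{eq:period}
\beta_0(z)=\int_{Hz}\eta'+\int_{\partial Hz}\theta\;\equiv\;-\int_{fz}\theta\pmod{\ZZ}.
\end{equation}

\smallskip

\textsf{Case (a).} The set $P(X)$ is $\cH^k$-null, so the last integral vanishes. Hence
$\beta:=\beta_0$ has integral periods.

\smallskip

\textsf{Case (b).} Let $U$ be the open $\rho$-neighbourhood of the compact set
$Z:=P^{-1}(\tau_{3a/2})$. By \eqref{eq:slow} we have $P(U)\subset\tau_a$. Therefore
\begin{equation}\label{eq:miss}
q(N_\tau)\cap U=\emptyset .
\end{equation}
The set $U$ has finitely many components $U_i$, and each $U_i$ contains an open ball
$B_i$ of radius $\rho$. The form $P^*\theta$ is bounded and measurable on $U$, and it
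vanishes outside $Z$. Let $t_i\in[0,1)$ be the fractional part of
$\int_{U_i}P^*\theta$.

For an $n$-chain $c$ of $N$, let $m_c$ be the multiplicity function of the chain $qc$ in
$X$. For an $n$-simplex $\sigma\in\cS_\tau$, put
$$
\beta(\sigma):=\beta_0(\sigma)+\sum_i\frac{t_i}{\vol B_i}\int_{B_i}m_\sigma\,d\!\vol .
$$
The area formula gives $\int_X|m_\sigma|\,d\!\vol\leq C_2\lambda^n$. The balls $B_i$ are
disjoint and have volume at least $\lambda^n$. Hence $|\beta|\leq C_1+C_2$.

If $\omega$ is an $(n+1)$-simplex, then $m_{\partial\omega}=0$, by Stokes' formula and
because every $n$-form on $X$ is closed. By \eqref{eq:miss}, the faces of $\omega$ that
lie in $N_\tau$ have multiplicity zero on $U$. So we still have $\delta\beta=o$.

Finally, let $z$ be an integral relative cycle. By \eqref{eq:miss}, the function $m_z$
is almost everywhere equal to an integer $m_i$ on $U_i$. The change of variables formula
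gives
$$
\int_{fz}\theta=\int_Um_z\,P^*\theta=\sum_im_i\int_{U_i}P^*\theta
\;\equiv\;\sum_im_it_i\pmod{\ZZ}.
$$
Since $\beta(z)=\beta_0(z)+\sum_im_it_i$, it follows from \eqref{eq:period} that
$\beta(z)\in\ZZ$.

\smallskip

In both cases, Lemma~\ref{lem:rounding} provides an integral cochain $b_\tau$ of
$(N,N_\tau)$ such that
\begin{equation}\label{eq:primitive}
\delta b_\tau=o\qquad\text{and}\qquad|b_\tau|\leq C_3 .
\end{equation}

\step{Step~4: pasting.}
We define a map $g$ from $N$ to the $k$-skeleton of $L$. Put $g:=\varphi$ on the
$(k-1)$-skeleton of $N$, and on every simplex that belongs to no $\cS_\tau$. By (i) this
defines $g$ on a subcomplex, and by (iii) its values lie in the $k$-skeleton.

On a $k$-simplex $\sigma\in\cS_\tau$, let $g:\sigma\to\partial\tau$ be a Lipschitz map
that agrees with $\varphi$ on $\partial\sigma$, and such that the cycle
$g\sigma-\varphi\sigma$ has degree $-b_\tau(\sigma)$ in the sphere $\partial\tau$. Such a
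map exists because $k\geq1$. If $b_\tau(\sigma)=0$, we take $g=\varphi$.

Now let $\omega\in\cS_\tau$ have dimension $k+1$. By (i) and (ii), no face of $\omega$
belongs to $\cS_{\tau'}$ for $\tau'\neq\tau$. So $g$ maps $\partial\omega$ to
$\partial\tau$, with degree $o(\omega)-\delta b_\tau(\omega)=0$. By Hopf's theorem it
extends to a map $\omega\to\partial\tau$, which can be taken to be Lipschitz.

After identification with standard simplices, each of these choices depends only on the
vertex map $\varphi$ and on at most $k+2$ integers, which are bounded by
\eqref{eq:primitive}. We make one choice for each such set of data. Then only finitely
many model maps occur, and the list of models depends only on $k$. Hence $g$ is
$C_4$-Lipschitz on each simplex, and $2C_4$-Lipschitz on $N$ by
Lemma~\ref{lem:nerve}(3).

The map $G:=g\circ p$ takes values in a complex of dimension at most $k$, and it is
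$C_5/r$-Lipschitz. Moreover, $g_w(y)>0$ implies $f_w(y)>0$. This follows from
\eqref{eq:weights} where $g=\varphi$, and from (ii) elsewhere. So $G_w(x)>0$ implies
$P_w(q(p(x)))>0$. By \eqref{eq:close}, the set $\{G_w>0\}$ therefore has diameter at most
$D'+R+2(D+r+3\lambda)$. We conclude by Lemma~\ref{lem:nerve}(2).
\end{proof}

\section{Computation of the dimension}\label{sec:dimension}

We first iterate Proposition~\ref{prop:reduction}, and then apply the result to Hilbert
domains, manifolds and groups.

\begin{theorem}\label{thm:gap}
Let $n\geq1$, and let $X$ be a proper metric space that has fillings and satisfies
$\cH^{n+1}(X)=0$.
\begin{enumerate}
\item If $\asdim X<\infty$, then $\asdim X\leq n+1$.
\item Suppose also that $X$ is an oriented Riemannian $n$-manifold without boundary, and
that $v(\rho):=\inf_x\vol B(x,\rho)$ tends to infinity with $\rho$. If
$\asdim X<\infty$, then $\asdim X\leq n$.
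\item Both statements hold for $\dimN$, provided that the fillings are linear and, in
the second one, that $v(\rho)\geq c\rho^n$ for some $c>0$ and all $\rho>0$. The constant
in the resulting covers depends only on $n$ and on the constants in the hypotheses.
\end{enumerate}
\end{theorem}

\begin{proof}~

\step{Points~(1) and~(2):}
Suppose that $\asdim X\leq k+1$, where $k\geq n+1$ in Point~(1) and $k\geq n$ in
Point~(2). Given $r>0$, choose an $(r,D,k+1)$-cover and put
$\lambda:=\Lambda(2D+2r)$. Next choose $\rho\geq\lambda$, taking care that
$v(\rho)\geq\lambda^n$ if $k=n$. Finally, choose an $(R,D',k+1)$-cover with
$R=33(k+2)^2\rho$.

Proposition~\ref{prop:reduction} gives a $(\kappa r,D'',k)$-cover with $D''$ finite.
Since $r$ is arbitrary and $\kappa$ does not depend on it, we have $\asdim X\leq k$. The
result follows by descending induction on $k$.

\step{Point~(3):}
Under these hypotheses, the numbers $D$, $\lambda$, $\rho$, $R$ and $D'$ can be chosen,
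in this order, to be fixed multiples of $r$. Then $D''$ is a fixed multiple of $r$ too.
\end{proof}

\bigskip

\begin{theorem}\label{thm:hilbert}
For each $n\geq1$ there is a constant $A_n$ such that every Hilbert domain
$\cC\subset\RR^n$ has an $(r,A_nr,n)$-cover for every $r>0$. Moreover,
$$
\asdim(\cC,\dC)=\dimN(\cC,\dC)=n .
$$
\end{theorem}

\begin{proof}
Equip $\cC$ with the Riemannian metric fixed in Section~\ref{sec:prelim}. Its distance
is bi-Lipschitz equivalent to $\dC$, with a constant that depends only on $n$. By
Proposition~\ref{prop:hilbert}, this manifold has linear fillings, finite
Assouad--Nagata dimension and $v(\rho)\geq c\rho^n$, again with constants that depend
only on $n$. Theorem~\ref{thm:gap}(3) gives the covers. The inequality
$\asdim\cC\geq n$ is \cite[Proposition~6.3]{MO14}.
\end{proof}

\bigskip

\begin{theorem}\label{thm:aspherical}
Let $n\geq1$.
\begin{enumerate}
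\item If $M$ is a closed connected aspherical smooth $n$-manifold, then
$\asdim\pi_1(M)\in\{n,\infty\}$.
\item If $X$ is a Hadamard $n$-manifold, then both $\asdim X$ and $\dimN X$ belong to
$\{n,\infty\}$.
\item If a group $\Gamma$ has a finite classifying complex of dimension $n$ and
$\asdim\Gamma<\infty$, then $\cd\Gamma\leq\asdim\Gamma\leq n+1$.
\end{enumerate}
\end{theorem}

\begin{proof}~

\step{Upper bounds in Points~(1) and~(3):}
Let $X$ be the universal cover of $M$, or of a finite simplicial classifying complex of
dimension $n$, with a lifted Riemannian or piecewise Euclidean length metric. Let
$\Gamma$ be the deck group. It is quasi-isometric to $X$, so
$\asdim\Gamma=\asdim X$. The space $X$ is proper and $\cH^{n+1}(X)=0$.

To construct fillings, fix an orbit $O\subset X$. By induction on $j$, we assign to each
ordered $(j+1)$-tuple of points of $O$ a Lipschitz $j$-simplex with these vertices, in a
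way that is $\Gamma$-equivariant and compatible with faces. This is possible for two
reasons. First, $\Gamma$ acts freely on tuples. Second, since $X$ is contractible, a
Lipschitz map on the boundary of a simplex has a continuous extension, and hence a
Lipschitz one by approximation.

Tuples of bounded length and bounded diameter fall into finitely many orbits, so the
corresponding simplices have bounded Lipschitz constants. Given $N$ and the points
$x_v$, order the vertices of $N$, move each $x_v$ to a nearest point of $O$, and use
these simplices. Thus $X$ has fillings, and Theorem~\ref{thm:gap}(1) applies.

In Point~(1), the manifold $X$ is also orientable and $\Gamma$ is infinite. By
cocompactness, $v(\rho)\to\infty$. So Theorem~\ref{thm:gap}(2) applies.

\step{Upper bounds in Point~(2):}
Join the images of adjacent vertices by geodesics, and fill the higher simplices one
dimension at a time by geodesic coning. Because the distance function is convex, each
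step multiplies the Lipschitz constant by a factor that depends only on the dimension of
the simplex. So $X$ has linear fillings. Volume comparison with $\RR^n$ gives
$v(\rho)\geq c\rho^n$. We apply Points~(2) and~(3) of Theorem~\ref{thm:gap}.

\step{Lower bounds:}
These are classical \cite{Gro93,Dra09}, and we recall the argument. Suppose that
$\asdim X<j$. Lemma~\ref{lem:nerve}(1) and a filling give proper maps
$X\xrightarrow{p}N\xrightarrow{q}X$ with $\dim N<j$, whose composition is at bounded
distance from the identity. In all three cases $X$ is uniformly contractible and finite
dimensional, so $q\circ p$ is properly homotopic to the identity. Hence
$H^j_c(X;\ZZ)=0$. But this group is non-zero for $j=n$ in Points~(1) and~(2), and for
$j=\cd\Gamma$ in Point~(3) \cite[Chapter~VIII]{Bro82}.
\end{proof}

\bigskip

\begin{corollary}\label{cor:mcg}
The mapping class group of a closed orientable surface of genus $g\geq2$ has asymptotic
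dimension $4g-5$ or $4g-4$.
\end{corollary}

\begin{proof}
Its asymptotic dimension is finite, by Bestvina, Bromberg and Fujiwara \cite{BBF15}. A
torsion-free subgroup $\Gamma$ of finite index has a finite classifying complex
\cite{Iva02}, and $\cd\Gamma=4g-5$ by Harer \cite{Har86}. Since $4g-5\geq3$, the finite
complex can be chosen of dimension $4g-5$ \cite[Theorem~VIII.7.1]{Bro82}. Now apply
Theorem~\ref{thm:aspherical}(3) to $\Gamma$.
\end{proof}

\end{document}
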